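\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{problem}{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Totally degenerate points]{Hypoellipticity of analytic second order operators at totally degenerate points}
\author{Claude}
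\date{Autonomous unpublished manuscript}

\begin{abstract}
Derridj and Ole\u{\i}nik--Radkevi\v{c} characterized the hypoelliptic second order operators with analytic coefficients and nonnegative characteristic form, under the hypothesis that the coefficients of order one and two have no common zero. We remove this hypothesis for the operators $L-c$ whose potential $c$ is positive at the common zeros, in particular for $L-\lambda$ with $L$ an arbitrary analytic diffusion generator and $\lambda>0$. Hypoellipticity holds if and only if the bracket condition holds away from the common zeros and, at each common zero, the drift has zero divergence and the linearized operator has no positive eigenvalue on quadratic forms. The set of common zeros may have any dimension and arbitrary singularities.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
\noindent
H\"ormander's Theorem \cite{H67} is the basic regularity criterion for degenerate second order equations: solutions are smooth as soon as the Lie brackets of the underlying vector fields span every direction. For analytic coefficients the condition is also necessary \cite{Der,OR}, with one exception. The converse says nothing about the points where all the vector fields vanish, and at such points it is false. In this work we find the condition which replaces it, for operators whose zeroth order term has there the strict sign required by the maximum principle. Earlier results are discussed in subsection \ref{ssec:origin}.

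Let $\Omega\subset\R^n$ be open. An operator $P$ is \emph{hypoelliptic} in $\Omega$ if, for every open set $U\subset\Omega$, every distribution $u$ on $U$ with $Pu\in C^\infty(U)$ is smooth. We present the result for sums of squares first, and treat general operators in subsection \ref{ssec:general}.

\subsection{Sums of squares}\label{ssec:squares}
Let $V_0,\dots,V_r$ be real analytic vector fields on $\Omega$, let $c$ be a real analytic function, and set
\begin{equation}\label{eq:squares}
P=V_1^2+\dots+V_r^2+V_0-c .
\end{equation}
A family of vector fields satisfies the \emph{bracket condition} at a point if the Lie algebra it generates spans the tangent space there. Denote by $Z$ the set of common zeros of $V_0,\dots,V_r$.

\begin{theorem}[H\"ormander \cite{H67}, Derridj \cite{Der}]\label{th:Derridj}
Assume that $Z=\emptyset$. The operator \eqref{eq:squares} is hypoelliptic if and only if $V_0,\dots,V_r$ satisfy the bracket condition at every point.
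\end{theorem}

No bracket is of any use at a point $p\in Z$, since all of them vanish there. The relevant object turns out to be the Lie algebra $\mathfrak g_p$ generated by the Jacobian matrices $DV_0(p),\dots,DV_r(p)$.

\begin{theorem}\label{th:squares}
Assume that $c>0$ on $Z$. The operator \eqref{eq:squares} is hypoelliptic in $\Omega$ if and only if:
\begin{itemize}
\item[(a)] $V_0,\dots,V_r$ satisfy the bracket condition on $\Omega\setminus Z$; and
\item[(b)] for every $p\in Z$, all eigenvalues of all matrices in $\mathfrak g_p$ have zero real part.
\end{itemize}
\end{theorem}
\noindent
This is a consequence of Theorem \ref{th:main} below. Here are two examples in $\R^2$. In both of them $Z=\{0\}$ and (a) holds.
\begin{enumerate}
\item Let $\varrho=x^2+y^2$. The operator $(x\partial_y-y\partial_x)^2+(\varrho\partial_x)^2+(\varrho\partial_y)^2-1$ is hypoelliptic.
\item The operator $(x\partial_y)^2+(y\partial_x)^2-1$ is not hypoelliptic. Both Jacobian matrices are nilpotent, but their bracket has eigenvalues $\pm1$.
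\end{enumerate}

\subsection{Operators with nonnegative characteristic form}\label{ssec:general}
We now consider
\begin{equation}\label{eq:P}
P=L-c,\qquad L=\sum_{j,k}a^{jk}\partial_j\partial_k+\sum_j b^j\partial_j ,
\end{equation}
where the coefficients of $L$ are real and smooth, and the matrix $a=(a^{jk})$ is symmetric and positive semidefinite. Such an operator need not be a sum of squares. We write
\[
L=S+Y,\qquad S=\sum_{j,k}\partial_j a^{jk}\partial_k,\qquad Y=\sum_j y^j\partial_j,\qquad X_j=\sum_k a^{jk}\partial_k ,
\]
so that $y^j=b^j-\sum_k\partial_k a^{jk}$. A point is \emph{totally degenerate} if all the $a^{jk}$ and $b^j$ vanish there, and $Z$ denotes the set of these points. For \eqref{eq:squares} this is the same set as before. Since $a\ge0$, the first derivatives of $a$ vanish on $Z$, and hence so does $Y$.

\begin{theorem}[Ole\u{\i}nik--Radkevi\v{c} {\cite[Chapter II, \S\S6 and 8]{OR}}]\label{th:OR}
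If $Y,X_1,\dots,X_n$ satisfy the bracket condition everywhere, then $Pu\in H^s_{loc}$ implies $u\in H^s_{loc}$, on every open subset and for every $s\in\R$. Conversely, if the coefficients of $P$ are real analytic, $Z=\emptyset$ and $P$ is hypoelliptic, then $Y,X_1,\dots,X_n$ satisfy the bracket condition everywhere.
\end{theorem}

Let $p\in Z$ and translate it to the origin. Let $Q(x)$ be the quadratic part of $a(x)$, which is again positive semidefinite, and let $Ax$ be the linear part of $Y$. The \emph{linear model} of $L$ at $p$ is
\begin{equation}\label{eq:model}
L_p=\sum_{j,k}\partial_j Q^{jk}(x)\partial_k+\la Ax,\nabla\ra .
\end{equation}
It preserves the space $\mathcal P_m$ of real homogeneous polynomials of degree $m$.

\begin{definition}[Neutral point]\label{def:neutral}
A point $p\in Z$ is \emph{neutral} if $\dv Y(p)=0$ and the endomorphism $L_p$ of $\mathcal P_2$ has no eigenvalue in $(0,\infty)$.
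\end{definition}

This is a condition on one number and one matrix of size $n(n+1)/2$, both determined by the $2$-jet of the coefficients. Our main result is the following:

\begin{theorem}\label{th:main}
Assume that the operator \eqref{eq:P} has real analytic coefficients and that $c>0$ on $Z$. Then $P$ is hypoelliptic in $\Omega$ if and only if:
\begin{itemize}
\item[(a)] $Y,X_1,\dots,X_n$ satisfy the bracket condition on $\Omega\setminus Z$; and
\item[(b)] every point of $Z$ is neutral.
\end{itemize}
In this case no derivative is lost: $Pu\in H^s_{loc}$ implies $u\in H^s_{loc}$ for every $s\in\R$.
\end{theorem}
\noindent
We prove it in subsection \ref{ssec:main}, as a consequence of Theorems \ref{th:nec} and \ref{th:suf}. For instance, if $g\ge0$ is analytic, then $g\Delta-1$ is hypoelliptic if and only if the Hessian of $g$ vanishes at every zero of $g$. For symmetric operators the potential may also be allowed to vanish:

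\begin{corollary}\label{cor:sym}
Let $a\ge0$ and $c\ge0$ be real analytic. Then $-\dv(a\nabla\,\cdot\,)+c$ is hypoelliptic if and only if $X_1,\dots,X_n$ satisfy the bracket condition wherever $a\neq0$, and every zero $p$ of $a$ is neutral and satisfies $c(p)>0$.
\end{corollary}

\begin{remark}\label{rk:hyp}
\begin{enumerate}
\item Conditions (a) and (b) do not involve $c$. Thus, if $L-\lambda$ is hypoelliptic for one $\lambda>0$, it is so for every $\lambda>0$.
\item Condition (b) is necessary even for $C^\infty$ coefficients. On the other hand, (a) and (b) are not sufficient in that class (see subsection \ref{ssec:example}).
\item Apart from Corollary \ref{cor:sym}, we do not treat points of $Z$ where $c\le0$. When $c(p)<0$, the linear model and the value $c(p)$ no longer decide the question. Indeed, $x^2\partial_x+1$ and $(x^2\partial_x)^2+1$ both have zero linear model and $c=-1$. The first operator is hypoelliptic, by Theorem \ref{th:main} applied to its opposite. The second one annihilates the bounded function $\cos(1/x)$.
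\end{enumerate}
\end{remark}

\subsection{Structure and notation}\label{ssec:structure}
Section \ref{sec:background} contains the energy estimates. In section \ref{sec:model} we show that the linear model at a neutral point almost preserves a Euclidean norm. In section \ref{sec:nec} we prove that neutrality is necessary, by comparing the positivity of the resolvent with Taylor expansions at $p$. Sufficiency is proved in section \ref{sec:suf}.

We use the following notation:
\begin{itemize}
\item $\|\cdot\|_s$ is the norm of $H^s$ on the torus $\T=\R^n/2\pi\mathbb Z^n$, and $\|\cdot\|=\|\cdot\|_0$. The $L^2$ product is $(\cdot,\cdot)$, and $\la\xi\ra=(1+|\xi|^2)^{1/2}$.
\item $\m^N$ is the space of smooth functions which vanish to order at least $N$ at the origin.
\item $P^t=S-Y-(c+\dv Y)$ is the transpose of $P$.
\end{itemize}

\subsection{Origin of the problem}\label{ssec:origin}
The hypothesis $Z=\emptyset$ is present in Theorems \ref{th:Derridj} and \ref{th:OR} since their appearance in the early 1970s, and it leaves the following question:

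\begin{problem}
Which second order operators with analytic coefficients and nonnegative characteristic form are hypoelliptic near a totally degenerate point?
\end{problem}

For $n=1$ the answer is contained in Kannai's classification of hypoelliptic ordinary differential operators \cite{Kan}. In higher dimension, the results known to us concern particular types of degeneracy. Helffer and Zuily \cite{HZ} proved that operators of Fuchs type along a hypersurface are not hypoelliptic. Baouendi and Sj\"ostrand \cite{BS} studied the analytic regularity of elliptic operators which degenerate at a single point. To our knowledge, no necessary and sufficient condition was available for $n\ge2$, even for $c=1$ and $Z$ a point. Theorem \ref{th:main} solves the problem whenever $c>0$ on $Z$.

Our proofs use three classical ideas. The first is that solutions of degenerate elliptic equations have a prescribed finite number of derivatives when $c$ is large enough in terms of that number (Kohn--Nirenberg \cite{KN}, and \cite[Chapter I]{OR}). We show that at a neutral point every positive value of $c$ is large enough. The second is Kohn's method of subelliptic multipliers and real radicals \cite{K79}, which allows us to localize along $Z$. The third is the use of homogeneous Lyapunov functions, as in the theory of moment stability of linear stochastic equations \cite{Kh}.

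\section{Background: Energy estimates}\label{sec:background}

In this section the coefficients are smooth and $c$ may be complex valued. All our questions are local, and it is convenient to transfer them to $\T$. Given a point, we choose affine coordinates centered at it and a small ball $U$ around the origin. We multiply $a$ and $Y$ by a nonnegative cut-off function, equal to $1$ near $\overline U$ and supported in $\Omega\cap(-\pi,\pi)^n$, and we extend $c$ from $\overline U$ to $\T$. This gives an operator of the form \eqref{eq:P} on $\T$ which coincides with $P$ on $U$. We call it a \emph{localization} of $P$ and denote it by the same letter.

The energy of a function $v$ on $\T$ is
\[
\E(v)=-(Sv,v)=\int\sum_{j,k}a^{jk}\,\partial_jv\,\overline{\partial_kv}.
\]
By the Cauchy--Schwarz inequality, $\|X_jv\|^2\le C\E(v)$. We recall the two estimates on which the first half of Theorem \ref{th:OR} rests. They do not require the bracket condition.

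\begin{proposition}[{\cite[Chapter II, \S6]{OR}, \cite[\S22.2]{H85}}]\label{prop:classical}
For all $v\in C^\infty(\T)$ and all $l$,
\begin{equation}\label{eq:oleinik}
\Big\|\sum_{j,k}(\partial_la^{jk})\partial_j\partial_kv\Big\|_{-1}^2\le C\big(\E(v)+\|v\|^2\big).
\end{equation}
If $X$ is one of $Y,X_1,\dots,X_n$, or an iterated bracket of these vector fields, there are $\delta\in(0,1]$ and $C$ such that for all $v\in C^\infty(\T)$
\begin{equation}\label{eq:bracket}
\|Xv\|_{\delta-1}\le C\big(\|Pv\|+\|v\|\big).
\end{equation}
\end{proposition}

We call \emph{weight} a smooth real function $\varphi$ on $\R^n$ such that $|\partial^\alpha\varphi(\xi)|\le K_\alpha\la\xi\ra^{-|\alpha|}$ for all $|\alpha|\ge1$. We put $\varphi_l=\partial\varphi/\partial\xi_l$ and $P_\varphi=e^{\varphi(D)}Pe^{-\varphi(D)}$. We need the exact term of order zero in the energy identity for $P_\varphi$.

\begin{lemma}\label{lem:energy}
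Define a symbol of order zero by
\[
e_\varphi(x,\xi)=c+\tfrac12\dv Y-\tfrac12\sum_{j,k,l,m}\varphi_l\varphi_m(\partial_l\partial_ma^{jk})\xi_j\xi_k-\sum_{j,l}\varphi_l(\partial_ly^j)\xi_j .
\]
Then, for all $v\in H^2(\T)$,
\begin{gather}
-\re(P_\varphi v,v)=\E(v)+\re\big(e_\varphi(x,D)v,v\big)+O\big(\|v\|_{-1/2}^2\big),\label{eq:energy}\\
\|Pv\|\le C\big(\|P_\varphi v\|+\|v\|\big).\label{eq:shift}
\end{gather}
The constants depend on $\varphi$ only through the $K_\alpha$.
\end{lemma}
\begin{proof}
Write $P=S+T-(c+\frac12\dv Y)$, where $T=Y+\frac12\dv Y$ is skew-symmetric. For $\xi,\eta\in\mathbb Z^n$ put $\zeta=\xi-\eta$. In the Fourier basis, the matrices of $S$ and $T$ are
\[
-\sum_{j,k}\widehat{a^{jk}}(\zeta)\,\xi_j\eta_k
\qquad\text{and}\qquad
\frac i2\sum_j\widehat{y^j}(\zeta)\,(\xi_j+\eta_j).
\]
Conjugation by $e^{\varphi(D)}$ multiplies each entry by $e^{d}$, where $d=\varphi(\xi)-\varphi(\eta)$. In the Hermitian part of $P_\varphi$, the first matrix is therefore multiplied by $\cosh d$ and the second by $\sinh d$. The bounds on $\varphi$ and Peetre's inequality give
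\[
e^{|d|}\le C\la\zeta\ra^{C},\qquad d=\nabla\varphi(\eta)\cdot\zeta+O\big(\la\zeta\ra^4\la\eta\ra^{-2}\big).
\]
Replace $\cosh d$ by $1+\frac12(\nabla\varphi(\eta)\cdot\zeta)^2$ and $\sinh d$ by $\nabla\varphi(\eta)\cdot\zeta$. In the term of order zero, replace $e^d$ by $1$. Since the Fourier coefficients decrease rapidly, the error has entries $O(\la\zeta\ra^{-N}\la\eta\ra^{-1})$ for every $N$. By Schur's test it is bounded from $H^{-1/2}$ to $H^{1/2}$. As multiplication by $i\zeta_l$ corresponds to differentiating a coefficient, we obtain \eqref{eq:energy}.

The same expansion to first order shows that $P_\varphi-P$ differs from
\[
-i\sum_{l}\varphi_l(D)\sum_{j,k}(\partial_la^{jk})\partial_j\partial_k
\]
by an operator bounded on $L^2$. By \eqref{eq:oleinik} and \eqref{eq:energy},
\[
\|(P_\varphi-P)v\|^2\le C\big(\E(v)+\|v\|^2\big)\le C\big(\|P_\varphi v\|\,\|v\|+\|v\|^2\big),
\]
which implies \eqref{eq:shift}.
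\end{proof}

The next lemma is well known (see \cite[Chapter I]{OR}). We include its short proof.

\begin{lemma}[Resolvent]\label{lem:resolvent}
Assume that $c$ is real and $c\ge c_0>0$ on $\T$. For every real $f\in L^\infty(\T)$ there is a unique $Rf\in L^\infty(\T)$ with $-PRf=f$ in the sense of distributions. Moreover $\|Rf\|_{L^\infty}\le\|f\|_{L^\infty}/c_0$, and $Rf\ge0$ if $f\ge0$.
\end{lemma}
\begin{proof}
Let $\lambda\ge0$. Solve the elliptic equation $(\lambda-P-\varepsilon\Delta)u_\varepsilon=f_\varepsilon$, where $f_\varepsilon$ is a mollification of $f$, apply the maximum principle, and take a weak-$*$ limit as $\varepsilon\to0$. This gives a solution of $(\lambda-P)u=f$ with $\|u\|_{L^\infty}\le\|f\|_{L^\infty}/(\lambda+c_0)$, which is nonnegative if $f$ is.

By \eqref{eq:energy} with $\varphi=-2\log\la\xi\ra$, the operator $\lambda-P$ is injective on $L^2$ for large $\lambda$. Suppose that $u\in L^\infty$ and $Pu=0$. Then $u$ is the only bounded solution of $(\lambda-P)w=\lambda u$. Hence $\|u\|_{L^\infty}\le\frac{\lambda}{\lambda+c_0}\|u\|_{L^\infty}$, and $u=0$.
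\end{proof}

\section{The linear model}\label{sec:model}

In this section $M$ is any operator of the form \eqref{eq:model}, with $Q(x)\ge0$. We use repeatedly the following fact: if a smooth function $g\ge0$ vanishes at $x$, then $Mg(x)\ge0$. A homogeneous polynomial is called \emph{definite} if it is positive on $\R^n\setminus\{0\}$.

\subsection{Lyapunov functions}

\begin{lemma}\label{lem:positive}
\begin{itemize}
\item[(a)] Let $h>0$ be smooth and positively homogeneous of degree $m$ on $\R^n\setminus\{0\}$, with $Mh\le\mu h$. If $\lambda>\mu$, then $\lambda-M$ is invertible on $\mathcal P_m$, and its inverse preserves nonnegative polynomials.
\item[(b)] For $t\ge0$, the endomorphism $e^{tM}$ of $\mathcal P_m$ preserves nonnegative polynomials.
\item[(c)] If $q\in\mathcal P_m$ is nonnegative and $(\lambda-M)q=|x|^m$ for some $\lambda\in\R$, then $q$ is definite.
\end{itemize}
\end{lemma}
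\begin{proof}
(a) Let $q\in\mathcal P_m$ satisfy $(\lambda-M)q\ge0$. Suppose that the minimum $-\tau$ of $q/h$, attained at a point $x$, is negative. Then $q+\tau h\ge0$ vanishes at $x$, and so
\[
(\lambda-M)q(x)\le-\tau(\lambda-M)h(x)<0,
\]
a contradiction. Thus $q\ge0$. Applying this to $\pm q$ also gives injectivity.

(b) Part (a) applies to $h=|x|^m$ for some $\mu$, and $e^{tM}=\lim_k(1-tM/k)^{-k}$.

(c) At a zero $x\neq0$ of $q$ we would have $|x|^m=-Mq(x)\le0$.
\end{proof}

We say that $M$ is \emph{non-expanding} if it has no eigenvalue in $(0,\infty)$ on $\mathcal P_2$. Thus $p$ is neutral when $L_p$ is non-expanding and $\tr A=0$.

\begin{lemma}\label{lem:lyapunov}
\begin{itemize}
\item[(a)] $M$ is non-expanding if and only if, for every $\varepsilon>0$, there is a definite $q\in\mathcal P_2$ with $Mq\le\varepsilon q$.
\item[(b)] Suppose that there is $\gamma\in\R$ such that, for every even $N\ge2$, the equation $(\gamma-M)q=|x|^N$ has a nonnegative solution $q\in\mathcal P_N$. Then $M$ is non-expanding.
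\end{itemize}
\end{lemma}
\begin{proof}
(a) The condition is sufficient by Lemma \ref{lem:positive}(a). Conversely, if $M$ is non-expanding, then $q_\lambda=(\lambda-M)^{-1}|x|^2$ depends continuously on $\lambda>0$. The set of $\lambda$ for which $q_\lambda$ is definite is open and contains all large $\lambda$. It is closed in $(0,\infty)$ by Lemma \ref{lem:positive}(c). Hence we may take $q=q_\varepsilon$.

(b) The solution $q$ is definite and $Mq\le\gamma q$. The function $\tau\mapsto\tau^{2/N}$ is increasing and concave, so by the chain rule $h=q^{2/N}$ satisfies $Mh\le(2\gamma/N)h$. By Lemma \ref{lem:positive}(a), $M$ has no real eigenvalue larger than $2\gamma/N$ on $\mathcal P_2$. Now let $N\to\infty$.
\end{proof}

The next result turns the one-sided inequality of Lemma \ref{lem:lyapunov}(a) into separate two-sided bounds for the diffusion and for the drift.

\begin{proposition}\label{prop:rigid}
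Let $M$ be non-expanding. Then $\tr A\le0$. If $\tr A=0$, then for every $\varepsilon>0$ there are linear coordinates in which
\begin{equation}\label{eq:almost}
\la Q(x)x,x\ra\le\varepsilon\quad\text{and}\quad|\la Ax,x\ra|\le\varepsilon\qquad\text{for }|x|=1 .
\end{equation}
\end{proposition}
\begin{proof}
Write also $M=\sum Q^{jk}\partial_j\partial_k+\la Bx,\nabla\ra$. Both ways of writing $M$ are preserved by linear changes of coordinates, and so are $\tr A$ and $\tr B$. Below, $C$ depends only on $n$ and $\tr B$.

Let $0<\varepsilon\le1$. By Lemma \ref{lem:lyapunov}(a) there are coordinates in which $M|x|^2\le\varepsilon|x|^2$. We have
\begin{equation}\label{eq:two}
\tfrac12M|x|^2=\dv\big(Q(x)x\big)+\la Ax,x\ra=\tr Q(x)+\la Bx,x\ra .
\end{equation}
Let $[f]$ denote the mean of $f$ on the unit sphere. The vector field $Q(x)x$ is homogeneous of degree $3$, so the divergence theorem on the unit ball gives $[\dv(Q(x)x)]=(n+2)[\la Q(x)x,x\ra]$. Taking means in \eqref{eq:two}, we get
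\begin{equation}\label{eq:mean}
\frac\varepsilon2\ \ge\ \tfrac12\big[M|x|^2\big]=(n+2)\big[\la Q(x)x,x\ra\big]+\frac{\tr A}{n}=[\tr Q]+\frac{\tr B}{n}.
\end{equation}
Since $Q\ge0$ and $\varepsilon$ is arbitrary, $\tr A\le0$.

Suppose that $\tr A=0$. On the unit sphere, a nonnegative polynomial of degree at most $4$ is bounded by a dimensional constant times its mean. We apply this to $\la Q(x)x,x\ra$, to $\tr Q(x)$, and to $\varepsilon|x|^2-M|x|^2$, whose mean is at most $\varepsilon$ by \eqref{eq:mean}. For $|x|=1$ we obtain
\[
\la Q(x)x,x\ra\le C\varepsilon,\qquad \tr Q(x)\le C,\qquad \big|M|x|^2\big|\le C\varepsilon .
\]
Hence $|Q(x)x|^2\le\tr Q(x)\,\la Q(x)x,x\ra\le C\varepsilon$ on the sphere. As $Q(x)x$ is a cubic polynomial map, its divergence is at most $C\sqrt\varepsilon$ in absolute value there. By \eqref{eq:two}, $|\la Ax,x\ra|\le C\sqrt\varepsilon$. It remains to rename $\varepsilon$.
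\end{proof}

\subsection{The case of sums of squares}

\begin{proposition}\label{prop:squares}
For the operator \eqref{eq:squares}, a point $p\in Z$ is neutral if and only if all eigenvalues of all matrices in $\mathfrak g_p$ have zero real part.
\end{proposition}
\begin{proof}
Put $A_j=DV_j(p)$. Here $a=\sum_{j\ge1}V_j\otimes V_j$ and $Y=V_0-\sum_{j\ge1}(\dv V_j)V_j$. Therefore
\[
\la Q(x)x,x\ra=\sum_{j\ge1}\la A_jx,x\ra^2,\qquad A=A_0-\sum_{j\ge1}(\tr A_j)A_j,
\]
and $L_p=\sum_{j\ge1}\la A_jx,\nabla\ra^2+\la A_0x,\nabla\ra$.

Suppose that $p$ is neutral and let $\varepsilon\le1$. In the coordinates of \eqref{eq:almost}, the symmetric parts of $A_1,\dots,A_r$ have norm at most $\sqrt\varepsilon$. Since $\varepsilon$ is arbitrary, their traces vanish. Thus $A=A_0$, and the same bound holds for $A_0$. A product $e^{t_1A_{j_1}}\cdots e^{t_kA_{j_k}}$ then has norm at most $\exp(\sqrt\varepsilon\sum|t_l|)$ in these coordinates, so its spectral radius is at most $1$. These products form the connected Lie group with Lie algebra $\mathfrak g_p$. Hence, for $F\in\mathfrak g_p$, both $e^{F}$ and $e^{-F}$ have spectral radius at most $1$, as required.

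Conversely, choose a composition series of the $\mathfrak g_p$-module $\R^n$. On each irreducible quotient, the image of $\mathfrak g_p$ is reductive and its center acts semisimply. Its semisimple part is compact, since otherwise it would contain an element with a nonzero real eigenvalue. Its center has imaginary eigenvalues. So the image generates a relatively compact group, which preserves a scalar product. There is thus a basis in which all the $A_j$ are block triangular, with skew-symmetric diagonal blocks. In particular $\tr A=0$. By rescaling the blocks of the basis, we make the off-diagonal blocks tend to zero while the diagonal ones stay fixed. Then $L_p|x|^2$ tends to zero, and Lemma \ref{lem:lyapunov}(a) applies.
\end{proof}

\section{Necessity of neutrality}\label{sec:nec}

The result of this section requires neither analyticity nor a bracket condition.

\begin{theorem}\label{th:nec}
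Let \eqref{eq:P} have smooth real coefficients, and let $p\in Z$ satisfy $c(p)>0$. If $P$ is hypoelliptic in a neighbourhood of $p$, then $p$ is neutral.
\end{theorem}

Take $p=0$ and choose a localization such that $P$ is hypoelliptic in $U$ and $c\ge c_0>0$ on $\T$. Let $R$ be the resolvent of Lemma \ref{lem:resolvent}. For each even $N\ge2$, fix $\theta_N\in C^\infty(\T)$, positive outside the origin and equal to $|x|^N$ near it. Let $L_p'$ be the operator obtained from $L_p$ by replacing $A$ with $-A$.

Since $a^{jk}\in\m^2$ and $b^j\in\m$, both $P$ and $P^t$ preserve each $\m^m$. On $\m^m/\m^{m+1}=\mathcal P_m$ they induce, respectively,
\[
P_0=L_p-c(0)\qquad\text{and}\qquad P_0'=L_p'-c(0)-\tr A .
\]
The Theorem follows from Claims 1 and 3 below. Indeed, Proposition \ref{prop:rigid} then gives $\tr A\le0$ and $-\tr A\le0$.

\medskip\noindent
\textbf{Claim 1:} $L_p$ is non-expanding.
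\begin{proof}
Fix an even $N\ge2$ and set $u_k=R^k\theta_N$ for $k\ge0$. These functions are nonnegative and $-Pu_{k+1}=u_k$. By hypoellipticity and induction, they are smooth in $U$. Let $m_k$ be the order of vanishing of $u_k$ at the origin. Since $P$ preserves each $\m^m$, we have $N=m_0\ge m_1\ge m_2\ge\cdots$. The leading Taylor term $q_k\in\mathcal P_{m_k}$ of $u_k$ is nonnegative and nonzero.

Suppose that $m_k<m_{k-1}$ for some $k\ge1$. Then $P_0q_k=0$. If we had $m_{k+1}=m_k$, then $P_0q_{k+1}=-q_k$, and
\[
e^{tP_0}q_{k+1}=q_{k+1}-tq_k
\]
would take negative values for large $t$. This contradicts Lemma \ref{lem:positive}(b). Hence $m_{k+1}<m_k$.

Thus $m_1<N$ would produce an infinite strictly decreasing sequence of nonnegative integers. Consequently $m_1=N$, which means that $(c(0)-L_p)q_1=|x|^N$. We conclude by Lemma \ref{lem:lyapunov}(b).
\end{proof}

This argument cannot be repeated for $P^t$, which is not known to be hypoelliptic. We replace it by a weighted estimate, whose failure would produce a singular solution of $Pu=0$.

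\medskip\noindent
\textbf{Claim 2:} For every $N\ge1$, the operator $P^t$ is bijective on $C^\infty(\T)/\m^N$. For every even $N\ge2$, there are $C,r>0$ such that
\begin{equation}\label{eq:green}
\int\theta_N\,R\phi\le C\int\theta_N\,\phi
\end{equation}
for all smooth $\phi\ge0$ supported in $\{|x|<r\}$.
\begin{proof}
The dual of $C^\infty(\T)/\m^N$ is the span $\mathcal D_N$ of the derivatives of $\delta_0$ of order less than $N$. The operator $P$ preserves this finite dimensional space. By hypoellipticity it is injective there, hence bijective. This proves the first assertion.

Suppose that the second one fails, and write $\theta=\theta_N$. There are then smooth functions $\phi_k\ge0$, supported in $\{|x|<1/k\}$, such that $w_k=R\phi_k\ge0$ satisfy
\[
\int\theta w_k=1,\qquad\int\theta\phi_k\longrightarrow0 .
\]
Let $J\psi$ be the Taylor polynomial of degree $N-1$ of $\psi$ at the origin, multiplied by a fixed cut-off function equal to $1$ near the origin. We have $|\psi-J\psi|\le C\|\psi\|_{C^N}\theta$. The distributions $\psi\mapsto\int w_k(\psi-J\psi)$ are therefore bounded in the dual of $C^N(\T)$, and a subsequence converges weakly to a distribution $u$. Along this subsequence,
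\begin{equation}\label{eq:limit}
u(\psi)=\lim_k\int w_k\psi\qquad\text{for all }\psi\in\m^N .
\end{equation}
If $\psi\in\m^N$, then $P^t\psi\in\m^N$ and $|\psi|\le C\theta$. Hence
\[
u(P^t\psi)=-\lim_k\int\phi_k\psi=0 .
\]
So $Pu\in\mathcal D_N$. After subtracting an element of $\mathcal D_N$ from $u$, which does not affect \eqref{eq:limit}, we may assume that $Pu=0$ on $\T$. In particular $u$ is smooth in $U$. By \eqref{eq:limit}, $u(\theta)=1$.

We now show that $u$ is bounded. Let $\beta\in C^\infty(\T)$ vanish near the origin and equal $1$ outside a compact subset of $U$. The coefficients of the first order operator $[P,\beta]$ are supported in a compact subset $K$ of an open set $U'\Subset U\setminus\{0\}$. By hypoellipticity and the closed graph theorem, all solutions $w\in L^1(U')$ of $Pw=0$ satisfy
\[
\sup_K\big(|w|+|\nabla w|\big)\le C\|w\|_{L^1(U')} .
\]
For large $k$ this applies to $w_k$, and the right side is bounded because $\inf_{U'}\theta>0$. Therefore $P(\beta w_k)=[P,\beta]w_k$ is bounded in $L^\infty(\T)$, uniformly for large $k$. By Lemma \ref{lem:resolvent}, so is $\beta w_k$. From \eqref{eq:limit} we get $\beta u\in L^\infty$, and thus $u\in L^\infty(\T)$.

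The uniqueness in Lemma \ref{lem:resolvent} now gives $u=0$, which contradicts $u(\theta)=1$.
\end{proof}

\noindent
\textbf{Claim 3:} $L_p'$ is non-expanding.
\begin{proof}
Fix an even $N\ge2$. By Claim 2 there is a real $\psi\in C^\infty(\T)$ such that $-P^t\psi-\theta_N\in\m^{N+2}$. Since $P^t$ is injective modulo $\m^N$, we have $\psi\in\m^N$. Its Taylor term $q$ of degree $N$ satisfies $-P_0'q=|x|^N$. Moreover $-P^t\psi\ge-C\theta_{N+2}$ on $\T$.

Let $\phi\ge0$ be smooth and supported sufficiently close to the origin. Using $R\phi\ge0$, and then \eqref{eq:green} with $N+2$ in place of $N$, we get
\[
\int\psi\phi=\int(-P^t\psi)\,R\phi\ \ge\ -C\int\theta_{N+2}\,R\phi\ \ge\ -C'\int\theta_{N+2}\,\phi .
\]
Hence $\psi\ge-C'|x|^{N+2}$ near the origin, and so $q\ge0$. We conclude by Lemma \ref{lem:lyapunov}(b), with $\gamma=c(0)+\tr A$.
\end{proof}

\section{Regularity at neutral points}\label{sec:suf}

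\subsection{Subelliptic multipliers}
By a \emph{bracket determinant} we mean the determinant of $n$ vector fields chosen among $Y,X_1,\dots,X_n$ and their iterated brackets. Analyticity enters the proof of sufficiency only through the following property, which is invariant under linear changes of coordinates.

\begin{definition}\label{def:loj}
The operator $L$ \emph{degenerates polynomially} at $p\in Z$ if there are a finite sum $G$ of squares of bracket determinants, an integer $m\geq1$ and a constant $C$ such that $\dist(x,Z)^m\le CG(x)$ near $p$.
\end{definition}

There is no subelliptic estimate at a point of $Z$, as one sees by dilating a test function. Following Kohn \cite{K79}, we recover such an estimate after multiplication by a function which vanishes on $Z$.

\begin{lemma}\label{lem:multiplier}
Suppose that $L$ degenerates polynomially at the origin, and take a localization with $U$ small enough. Let $I$ be the set of real functions in $C_c^\infty(U)$ which vanish on $Z\cap U$. There is $\sigma\in(0,1/2]$ such that, for every $\rho\in I$,
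\begin{equation}\label{eq:multiplier}
\|\rho v\|_{2\sigma}\le C_\rho\big(\|Pv\|+\|v\|\big),\qquad v\in H^2(\T).
\end{equation}
\end{lemma}
\begin{proof}
By density we may take $v$ smooth. We form $G$ with the vector fields of the localization. By Cramer's rule, each $G\partial_j$ is a combination, with smooth coefficients, of finitely many vector fields satisfying \eqref{eq:bracket}. Hence $\|Gv\|_\delta\le C(\|Pv\|+\|v\|)$ for some $\delta\in(0,1]$.

We may assume that $m=2^\ell$. A function $\rho\in I$ satisfies $|\rho|\le C\dist(\cdot,Z)$ in $U$, so $|\rho|^m\le CG$ on $\T$. The commutator of $\la D\ra^\delta$ with a smooth function is bounded on $L^2$. Therefore
\[
\|\rho^mv\|_\delta\le\|\rho^m\la D\ra^\delta v\|+C\|v\|\le C\|G\la D\ra^\delta v\|+C\|v\|\le C\|Gv\|_\delta+C\|v\| .
\]
For the same reason, if $g$ is smooth and real and $0<\tau\le1$, then
\[
\|gv\|_{\tau/2}^2=\big(g\la D\ra^\tau gv,v\big)\le\|g^2v\|_\tau\|v\|+C\|v\|^2 .
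\]
Applying this $\ell$ times gives \eqref{eq:multiplier} with $2\sigma=\delta/m$.
\end{proof}

\subsection{Regularity without loss}

\begin{theorem}\label{th:suf}
Let \eqref{eq:P} have smooth coefficients, with $c$ possibly complex valued. Let $p\in Z$ be a neutral point at which $L$ degenerates polynomially and $\re c(p)>0$. If $u$ is a distribution and $Pu\in H^s$ near $p$, then $u\in H^s$ near $p$.
\end{theorem}
\begin{proof}
Take $p=0$ and put $c_0=\re c(0)$. We say that $u$ \emph{has regularity} $t$ if $u,X_1u,\dots,X_nu$ belong to $H^t$ in some neighbourhood of the origin. This notion does not depend on the linear coordinates, and it holds for some $t=s_0<s$.

\medskip\noindent
\emph{Step I - Choice of coordinates:} For $t\in[s_0,s]$ and $0<\varepsilon\le1$, consider
\[
\varphi(\xi)=t\log\la\xi\ra-3\log\la\varepsilon\xi\ra,\qquad\Lambda_t=e^{\varphi(D)} .
\]
These weights have uniform constants $K_\alpha$. For fixed $t$, the $\Lambda_t$ form a bounded family of operators of order $t$, and each of them has order $t-3$. In what follows, ``bounded'' means bounded uniformly in $\varepsilon$. Note that $f\in H^{t+\tau}$ if and only if $\Lambda_tf$ is bounded in $H^\tau$.

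We have $\nabla\varphi(\xi)=\kappa\,\xi/|\xi|^2$, where $|\kappa|\le K:=\max(|s_0|,|s|)+3$. Since $\tr A=0$, the symbol of Lemma \ref{lem:energy} satisfies, with $\omega=\xi/|\xi|$,
\[
\re e_\varphi(0,\xi)=c_0-\kappa^2\la Q(\omega)\omega,\omega\ra-\kappa\la A\omega,\omega\ra .
\]
By Proposition \ref{prop:rigid}, we can choose the linear coordinates so that this is at least $3c_0/4$ whenever $|\kappa|\le K$. We localize in these coordinates as in Lemma \ref{lem:multiplier}. The symbols $e_\varphi$ form a bounded family of order zero. There is thus a ball $U'\subset U$ around the origin such that
\begin{equation}\label{eq:positive}
\re e_\varphi(x,\xi)\ge c_0/2\qquad\text{for all }x\in U'\text{ and all }\xi,t,\varepsilon .
\end{equation}

After decreasing $\sigma$, we may assume that $(s-s_0)/\sigma$ is an integer. By induction, it is enough to prove that regularity $t-\sigma$ implies regularity $t$, for $t\in[s_0+\sigma,s]$. For a smooth function $\chi$ we have
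\begin{equation}\label{eq:leibniz}
P(\chi u)=\chi Pu+(L\chi)u+2Wu,\qquad W=\sum_j(\partial_j\chi)X_j .
\end{equation}
So, multiplying $u$ by a cut-off function, we may assume that $u$ and $Pu$ belong to $H^{t-\sigma}(\T)$, and that $Pu\in H^t$ near the origin.

\medskip\noindent
\emph{Step II - Gain for the multipliers:} Let $\rho\in I$. Applying \eqref{eq:multiplier} and \eqref{eq:shift} to $\Lambda_{t-\sigma}u\in H^2$, we get
\[
\|\rho\Lambda_{t-\sigma}u\|_{2\sigma}\le C\big(\|\Lambda_{t-\sigma}Pu\|+\|\Lambda_{t-\sigma}u\|\big)\le C .
\]
Since $[\rho,\Lambda_{t-\sigma}]u$ is bounded in $H^1$, it follows that $\rho u\in H^{t+\sigma}$. Also, $[\rho,\Lambda_t]u$ is bounded in $H^{1-\sigma}\subset H^\sigma$. Thus
\begin{equation}\label{eq:gain}
\rho u\in H^{t+\sigma}\quad\text{and}\quad\rho\Lambda_tu\ \text{ is bounded in }H^\sigma,\qquad\text{for all }\rho\in I .
\end{equation}

\medskip\noindent
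\emph{Step III - The energy estimate:} Let $\chi\in C_c^\infty(U')$ be real, equal to $1$ near the origin, and such that $\chi Pu\in H^t$. Write $\Lambda=\Lambda_t$ and $v=\Lambda(\chi u)$. Then $v\in H^2$, and $v$ is bounded in $H^{-1/2}$.

By \eqref{eq:positive} there is a smooth function $\vartheta\ge0$, independent of $\varepsilon$ and vanishing on the support of $\chi$, such that $\re e_\varphi+\vartheta\ge c_0/2$ everywhere. Note that $(P-\vartheta)(\chi u)=P(\chi u)$. We apply \eqref{eq:energy} to $P-\vartheta$ and use G\aa rding's inequality for the symbol $e_\varphi+\vartheta$. This gives
\begin{equation}\label{eq:coercive}
\E(v)+\frac{c_0}4\|v\|^2\le\big|\big(\Lambda P(\chi u),v\big)\big|+C .
\end{equation}

We estimate the right side by means of \eqref{eq:leibniz}. Write $W=\sum_kW^k\partial_k$ and $\Gamma=\sum_{j,k}a^{jk}\partial_j\chi\,\partial_k\chi$. Since $a$, its first derivatives and $b$ vanish on $Z$, the functions $L\chi$, $\partial_lW^k$ and $\Gamma$ belong to $I$. By \eqref{eq:gain}, the first two terms of \eqref{eq:leibniz} are in $H^t$, so they contribute at most $C\|v\|$. For the last term we write
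\[
(\Lambda Wu,v)=\big([\Lambda,W]u,v\big)-\big((\dv W)\Lambda u,v\big)-(\Lambda u,Wv).
\]
By the symbolic calculus, $[\Lambda,W]u=\sum_{k,l}T_{kl}\big((\partial_lW^k)u\big)+T'u$, where $T_{kl}$ and $T'$ are bounded families of orders $t$ and $t-1$. Hence, by \eqref{eq:gain}, both $[\Lambda,W]u$ and $(\dv W)\Lambda u$ are bounded in $L^2$. Finally, $|Wv|^2\le\Gamma\sum a^{jk}\partial_jv\,\overline{\partial_kv}$ pointwise. Using \eqref{eq:gain} once more,
\[
|(\Lambda u,Wv)|^2\le(\Gamma\Lambda u,\Lambda u)\,\E(v)\le\|\Gamma\Lambda u\|_\sigma\,\|\Lambda u\|_{-\sigma}\,\E(v)\le C\E(v).
\]

The right side of \eqref{eq:coercive} is therefore at most $C(1+\|v\|+\E(v)^{1/2})$, so $\|v\|$ and $\E(v)$ are bounded. The first bound means that $\chi u\in H^t$. Then $\Lambda X_j(\chi u)=X_jv+[\Lambda,X_j](\chi u)$ is bounded in $L^2$, and so $X_j(\chi u)\in H^t$. Thus $u$ has regularity $t$.
\end{proof}

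\subsection{An example with smooth coefficients}\label{ssec:example}
The hypothesis of polynomial degeneration cannot be dropped from Theorem \ref{th:suf}. In the spirit of the examples of Kusuoka and Stroock \cite{KS}, consider on $\{|y|<1/2\}\subset\R^2$ the operator
\[
P=g(x)\,\partial_x^2+x^4\partial_y^2-1,\qquad g(x)=e^{-1/x^4}.
\]
It is elliptic outside $Z=\{x=0\}$, and its linear model vanishes at every point of $Z$. The function
\[
u=\cos\big(e^{1/x^2}\big)\,e^{-(1+y)/x^2},
\]
extended by zero on $Z$, is continuous and satisfies $x^4\partial_y^2u=u$. Each derivative of $u$ is $O(e^{C/x^2})$ as $x\to0$, for some $C$, so $gu$, $g'u$ and $g''u$ are smooth. Hence
\[
Pu=\partial_x^2(gu)-2\partial_x(g'u)+g''u
\]
is smooth. But $\partial_x^2u$ is unbounded near every point of $Z$.

\subsection{Main result}\label{ssec:main}

\begin{proof}[Proof of Theorem \ref{th:main}]
If $P$ is hypoelliptic, then (a) follows from Theorem \ref{th:OR} applied on $\Omega\setminus Z$, and (b) follows from Theorem \ref{th:nec}.

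Conversely, assume (a) and (b), and let $p\in Z$. The coefficients of $L$ extend holomorphically to a complex neighbourhood of $p$, and all the bracket determinants extend to the same neighbourhood. An increasing sequence of coherent ideal sheaves is locally stationary. So finitely many bracket determinants have, near $p$, the same common zeros as all of them. Let $G$ be the sum of their squares. By (a), the real zero set of $G$ near $p$ is $Z$. By \L ojasiewicz's inequality \cite{Loj}, $\dist(x,Z)^m\le CG(x)$ near $p$, for some $m$ and $C$. Thus $L$ degenerates polynomially at $p$.

Now let $Pu\in H^s_{loc}$ on an open subset of $\Omega$. Then $u\in H^s$ near each of its points: on $Z$ by Theorem \ref{th:suf}, and elsewhere by Theorem \ref{th:OR}. Since $s$ is arbitrary, $P$ is hypoelliptic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:squares}]
By Theorems \ref{th:Derridj} and \ref{th:OR}, the conditions (a) of Theorems \ref{th:squares} and \ref{th:main} are both equivalent to the hypoellipticity of $P$ in $\Omega\setminus Z$. The conditions (b) are equivalent by Proposition \ref{prop:squares}.
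\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sym}]
Consider $P=S-c$. Here $Y=0$ and $Z=\{a=0\}$, and $P\delta_p=-c(p)\delta_p$ for $p\in Z$. Hypoellipticity therefore forces $c>0$ on $Z$, and under this condition Theorem \ref{th:main} applies.
\end{proof}

\end{document}
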